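# The Approximability of Tollbooth Pricing on Trees

Claude

*Autonomous unpublished manuscript*

## Abstract

In the tollbooth problem, a seller prices the $n$ edges of a tree to maximize revenue from $m$ customers, each of whom wants one path and has a budget. The best known results were APX-hardness and an $O(\log n/\log\log n)$-approximation. We prove that no constant-factor approximation exists unless P = NP. We also determine the approximability in each parameter up to lower-order factors, assuming NP has no quasi-polynomial-time algorithms. It is $(\log n)^{1-o(1)}$ in terms of the tree and $(\log m)^{1/2\pm o(1)}$ in terms of the customers. The second bound includes a new polynomial-time $O(\sqrt{\log m\log\log m})$-approximation. The proofs adapt the instance powering and the propagation rounding that Gupta, Talwar and Witmer used for Sparsest Cut.

## 1. Introduction

An instance of the **tollbooth problem** is a tree with $n$ edges and a list of $m$ customers. Customer $i$ has a path $P_i$ and a budget $b_i>0$. Given nonnegative edge prices $p$, she pays $p(P_i)=\sum_{e\in P_i}p(e)$ if this is at most $b_i$, and pays nothing otherwise. The maximum total payment is OPT. Polynomial time means polynomial in the whole input, and $\log$ is to base 2.

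### Previous results

Guruswami et al. [15] introduced the problem in 2005. They proved APX-hardness and gave an $O(\log n+\log m)$-approximation. Elbassioni, Raman, Ray and Sitters [10] improved the ratio to $O(\log n)$. Gamzu and Segev [12] improved it to $O(\log n/\log\log n)$, which has remained the best known ratio (see [21, 16]). One may assume $n=O(m)$, so the best ratio in terms of $m$ was $O(\log m/\log\log m)$.

If every path has at most $k$ edges, Balcan and Blum [4] give an $O(k)$-approximation. If the tree has a bounded number of leaves, Grandoni and Rothvoß [13] give a PTAS. Super-constant hardness is known when customers may want arbitrary sets of items [8, 7]. For trees, it was open whether a constant-factor approximation exists.

### New results

Let $\mathrm{QP}=\mathrm{DTIME}(2^{\operatorname{polylog}N})$.

**Theorem 1.**

(a) The tollbooth problem is NP-hard to approximate within any constant factor. For every large constant $k$, it is NP-hard to approximate within $\Omega(k/\log k)$ even when all paths have at most $k$ edges.

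(b) For every $\varepsilon>0$, there is no polynomial-time $(\log n)^{1-\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{QP}$.

(c) Under the Exponential Time Hypothesis, there is no polynomial-time $o(\log n/(\log\log n)^3)$-approximation.

Thus the Gamzu–Segev ratio is nearly optimal as a function of $n$. The instances in (b) and (c) have quasi-polynomially many customers. With fewer customers, for example $m=\operatorname{poly}(n)$, the ratio can be improved almost quadratically.

**Theorem 2.** There is a deterministic polynomial-time $O(\sqrt{\log m\,\log\log m})$-approximation.

**Theorem 3.** For every $\varepsilon>0$, there is no polynomial-time $(\log m)^{1/2-\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{QP}$.

### Methods and credit

We use two ideas from Gupta, Talwar and Witmer [14].

The first is **powering**. Scaled copies of an instance are nested, so that an honest solution gains at every level while a trivial way of cheating works at only a few levels. In pricing, the trivial cheat is to make one side of a customer's path free. We show that across $h$ levels this earns only $O(\log h)$ levels' worth of revenue.

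The second is **propagation rounding** of a pared-down lifted LP on a balanced decomposition. The two halves of a path become conditionally independent. For cuts this loses a factor of two. Here it yields revenue roughly $\mathrm{OPT}^2/\sum_i b_i$, which we balance against uniform pricing.

Encoding a choice by geometrically spaced budgets is standard in pricing reductions [8, 7]. The gadget in Section 3 is related to Feige's partition systems [11]. Section 5 uses the short code of Barak et al. [5] and influence decoding as in [17].

## 2. Powering

A **gadget** with $R$ options consists of:

- disjoint finite sets $U,W$ with full-support probability distributions $\mu_U,\mu_W$;
- for each $u\in U$, distributions $P_{u,1},\dots,P_{u,R}$ on $W$, called *options*, and a *reference* distribution $P_{u,0}$ on $W$.

We require
$$\mathbb E_{u\sim\mu_U}P_{u,j}=\mu_W\qquad(0\le j\le R).\tag{1}$$
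The gadget has *size* $S$ if every $\mu_U(u)P_{u,j}(w)$ is an integer multiple of $1/S$. In particular $|U|,|W|\le S$. Write $P(f)$ for the expectation of $f$ under $P$. Maxima over $j$ range over $1,\dots,R$.

The gadget is **$(c,h)$-complete** if some $A\subseteq W$ satisfies
$$\mu_W(A)\le1/h,\qquad \mathbb E_u\max_jP_{u,j}(A)\ge c.$$
It is **$(K,\delta)$-sound** if every $f:W\to[0,1]$ satisfies
$$\mathbb E_u\Big(\max_jP_{u,j}(f)-K\,P_{u,0}(f)\Big)_+\le\delta.$$

**Theorem 4.** From a gadget and an integer $h\ge1$, one can construct in time $(2^RhS)^{O(h)}$ a tollbooth instance with
$$n\le2(2S)^h,\qquad m\le(2^{R+1}hS)^h,$$
in which all paths have at most $h$ edges. With revenue divided by a known normalizing factor, the following hold.

(a) If the gadget is $(c,h)$-complete, then $\mathrm{OPT}\ge ch/2$.

(b) If it is $(K,\delta)$-sound, then $\mathrm{OPT}\le5+2\delta h+2K(1+8\ln(h+1))$.

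### Construction

Let $\mu=(\mu_U+\mu_W)/2$. Take the tree of words of length at most $h$ over the alphabet $U\cup W$. The edge from $\omega$ to $\omega a$ has *level* $|\omega|$. Contract it if $a\in W$. We continue to name vertices by words and regard contracted edges as having price zero.

Put $\theta_t=(h2^R)^t$, and put $b_{t,j}=h2^j\theta_t$ for $0\le t<h$ and $1\le j\le R$. Then $b_{t,j}\le\theta_{t+1}$. In the lexicographic order of $(t,j)$, the budgets at least double at each step.

For each $(t,j)$ create a population of customers with budget $b_{t,j}$ and total weight $1/b_{t,j}$. Its weight is distributed over paths as follows. Draw
$$\omega\sim\mu^t,\qquad u\sim\mu_U,\qquad w\sim P_{u,j},\qquad \omega'\sim\mu^{h-t-1},$$
and take the path from $\omega u$ to $\omega w\omega'$. Its *head* is the edge $(\omega,\omega u)$. Its *tail* is the path from $\omega$ to $\omega w\omega'$.

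The total weight is at most 1, and all weights are multiples of $1/Z$, where $Z=(2S)^h\theta_h$. Replacing weight $x$ by $xZ$ identical customers gives an ordinary instance of the stated size. We calculate with the weights, so the normalizing factor is $Z$.

### Proof of (a)

Let $j(u)$ maximize $P_{u,j}(A)$. If $\omega$ contains no letter of $A$, price the edge $(\omega,\omega u)$ at $b_{|\omega|,j(u)}$. Price all other edges at zero.

Consider a customer with $j=j(u)$, with $w\in A$, and with $\omega$ avoiding $A$. Her tail is free, so she pays her whole budget. The word $\omega$ avoids $A$ with probability at least $1-t/(2h)\ge1/2$. Each level therefore earns at least $c/2$. ∎

### Proof of (b)

Fix any prices. We split each payment into the tail price and the head price.

**Tails.** For a word $x$ of length $h$, let $d_t(x)$ be the price of the path from its length-$t$ prefix to $x$. This is nonincreasing in $t$. By (1), the endpoint $\omega w\omega'$ in population $(t,j)$ has distribution $\mu^h$ conditioned on an event of probability $1/2$. So tails earn at most
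$$2\,\mathbb E_{x\sim\mu^h}\sum_{t,j}\frac{d_t(x)}{b_{t,j}}\,\mathbf 1[d_t(x)\le b_{t,j}]\le4,$$
because the ratios at least halve at each step.

**Cheap heads.** Call a level-$t$ edge *expensive* if its price exceeds $\theta_t$, and *cheap* otherwise. Cheap heads earn at most $\sum_{t,j}\theta_t/b_{t,j}\le1$.

**Expensive heads.** Let $I(\omega a)$ indicate that the edge $(\omega,\omega a)$ is expensive. Extend $\omega$ to length $h$ by independent letters from $\mu$, and let $F(\omega)$ be the probability that the extension uses no expensive edge. Put $f_\omega(w)=F(\omega w)$.

A level-$t$ customer cannot afford an expensive edge of level greater than $t$. Hence, conditional on $\omega$ and $u$, an expensive head of price $p$ earns at most
$$\sum_{j:\,b_{t,j}\ge p}\frac{p}{b_{t,j}}P_{u,j}(f_\omega)\le2\max_jP_{u,j}(f_\omega).$$
Define
$$\Gamma(\omega)=\mathbb E_{u\sim\mu_U,\;w\sim P_{u,0}}\big[I(\omega u)F(\omega w)\big].$$
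By soundness, expensive heads earn at most $2\delta h+2K\sum_{t<h}\mathbb E_{\omega\sim\mu^t}\Gamma(\omega)$. It remains to prove
$$\sum_{t<h}\mathbb E_{\omega\sim\mu^t}\Gamma(\omega)\le1+8\ln(h+1).\tag{2}$$

Let $\phi(x)=\int_0^x\ln(1+hz)\,dz$. This function is increasing and convex, with $\phi(0)=0$ and $\phi(1)\le\ln(h+1)$. Since $\phi''\ge1/(y+1/h)$ on $[0,y]$,
$$\frac{\phi(0)+\phi(y)}2-\phi(y/2)\ge\frac{y^2}{8(y+1/h)}\ge\frac{y-1/h}8.\tag{3}$$

Put $G(\omega a)=(1-I(\omega a))F(\omega a)$. By (1) with $j=0$,
$$F(\omega)=\mathbb E_{a\sim\mu}G(\omega a)=\mathbb E_{u,\;w\sim P_{u,0}}\frac{G(\omega u)+G(\omega w)}2.$$
Apply $\phi$ and Jensen's inequality. For pairs with $I(\omega u)=1$, we have $G(\omega u)=0$ and $G(\omega w)=F(\omega w)$, so (3) applies. For the other pairs, use convexity. Since $G\le F$, we obtain
$$\phi(F(\omega))\le\mathbb E_{a\sim\mu}\phi(F(\omega a))-\frac{\Gamma(\omega)-1/h}8.$$
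Average over $\omega\sim\mu^t$ and sum over $t$. The $\phi$ terms telescope to at most $\phi(1)$, which proves (2). ∎

## 3. Proof of Theorem 1

A *projection game* is a bipartite multigraph with edge set $E$, a left alphabet and a right alphabet. Each edge $e$ carries a map $\pi_e$ from the left alphabet to the right one. A labeling satisfies $e$ if $\pi_e$ maps its left label to its right label. The value, $\operatorname{val}$, is the largest fraction of edges that one labeling satisfies.

A random left vertex $v$ always means the left end of a uniform edge, and likewise on the right. We write $e\sim v$ for a uniform edge at $v$, and $q_e$ for the right end of $e$.

Suppose numbers $J_q(b)\ge0$ satisfy $\sum_bJ_q(b)\le s$ for every right vertex $q$. Then
$$\mathbb E_v\max_a\mathbb E_{e\sim v}J_{q_e}(\pi_e(a))\le s\cdot\operatorname{val}.\tag{4}$$
Indeed, give $v$ its maximizing label, and give $q$ label $b$ with probability at least $J_q(b)/s$.

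We use the PCP theorem with parallel repetition [2, 3, 20] in the following form.

> For every $\ell\ge1$, a 3SAT formula of length $N$ can be converted in time $N^{O(\ell)}$ into a projection game with alphabets of size $2^{O(\ell)}$. Its value is 1 if the formula is satisfiable, and at most $2^{-3\ell}$ otherwise.

**The gadget.** Let $h=2^\ell$. View the right alphabet as a subset of $\mathbb F_2^k$ with $k=O(\ell)$. Let $\mathcal Y$ be the set of affine maps $\mathbb F_2^k\to\mathbb F_2^\ell$. For uniform $y\in\mathcal Y$, the values $y(b)$ are uniform and pairwise independent.

- A random member of $U$ is $(v,z)$, where $v$ is a random left vertex and $z\in\mathbb F_2^\ell$ is uniform.
- A random member of $W$ is $(q,y)$, where $q$ is a random right vertex and $y\in\mathcal Y$ is uniform.
- Options are indexed by pairs $(a,j)$, where $a$ is a left label and $j\in\mathbb F_2^\ell$. Option $(a,j)$ of $(v,z)$ draws $e\sim v$, draws $y$ uniformly subject to $y(\pi_e(a))=z+j$, and outputs $(q_e,y)$.
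- The reference distribution does the same with $y$ unconditioned.

Condition (1) holds because $z$ is uniform. We have $R=h^{O(1)}$ and $S=h|E||\mathcal Y|$, so $\log S=O(\ell\log N+\ell^2)$.

**Completeness.** Suppose the labels $a_v,b_q$ satisfy every edge. The set $A=\{(q,y):y(b_q)=0\}$ has measure $1/h$. Option $(a_v,z)$ of $(v,z)$ is supported in $A$. So the gadget is $(1,h)$-complete.

**Soundness.** Given $f:W\to[0,1]$, define
$$\Delta_q(b,z)=\mathbb E[f(q,y)\mid y(b)=z]-\mathbb E_yf(q,y),\qquad J_q(b)=\mathbb E_z\Delta_q(b,z)^2.$$
For distinct $b$, the spaces of mean-zero functions of $y(b)$ are orthogonal. Bessel's inequality therefore gives $\sum_bJ_q(b)\le1$. Also $\Delta_q(b,z)^2\le hJ_q(b)$.

The expectation of $f$ under option $(a,j)$ exceeds its reference expectation by
$$\mathbb E_{e\sim v}\Delta_{q_e}(\pi_e(a),z+j)\le\big(h\,\mathbb E_{e\sim v}J_{q_e}(\pi_e(a))\big)^{1/2}.$$
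By Jensen's inequality and (4), the gadget is $(1,\sqrt{h\cdot\operatorname{val}})$-sound. For an unsatisfiable formula, it is $(1,1/h)$-sound.

**Parameters.** Theorem 4 gives $\mathrm{OPT}\ge h/2$ for satisfiable formulas and $\mathrm{OPT}\le9+16\ln(h+1)$ otherwise. The gap is $\Omega(h/\log h)$. The reduction takes time $2^{h^{O(1)}\log N}$, and
$$\log n=O\big(h\log h\,(\log N+\log h)\big).$$

For (a), take $h$ constant.

For (b), take $h=\Theta((\log N)^C)$ with $C\ge2/\varepsilon$. The reduction is quasi-polynomial, and $\log n\le h^{1+\varepsilon}$ for large $N$. Thus $(\log n)^{1-\varepsilon}\le h^{1-\varepsilon^2}$, which is smaller than the gap.

For (c), take $h=\Theta(N^\eta)$ for a small constant $\eta>0$. The reduction takes time subexponential in the number of variables. Since $\log n=O(h\log^2h)$, the gap is $\Omega(\log n/(\log\log n)^3)$. ∎

## 4. Proof of Theorem 2

### 4.1 Preprocessing and uniform prices

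Assume $m\ge16$; otherwise guess the set of buyers and solve an LP. Discard customers with empty paths. Repeatedly delete leaves and suppress degree-two vertices that are not endpoints of any path. Then subdivide every edge once. The resulting instance is equivalent, has $n=O(m)$, and has at least two edges in every path.

Scale the budgets so that the largest is $M=2nm$. Then $\mathrm{OPT}\ge M$. Cap optimal prices at $M$ and round them down to integers. This loses at most $nm$, so the resulting pricing $p^*$ earns at least $\mathrm{OPT}/2$. Under $p^*$, every path costs at most $L=nM$.

Let $B=\sum_ib_i$. Customers with $b_i\ge n$ hold at least half of $B$, and each of them has $b_i/|P_i|\in[1,M]$. Each therefore pays at least $b_i/2$ under one of the uniform edge prices $1,2,4,\dots,2^{\lfloor\log M\rfloor}$. As in [15], the best of these uniform prices earns at least
$$\frac{B}{4(\log M+1)}.\tag{5}$$

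### 4.2 A balanced decomposition

A *boundary vertex* of a subtree is one of its vertices that is incident with an edge outside it. A *cluster* is a subtree with at most two boundary vertices. Its *spine* is the path between them, and is empty if there are fewer than two. We use top trees [1]:

> One can compute in polynomial time a binary hierarchy of clusters of depth $O(\log n)$. Its root is the whole tree and its leaves are the single edges. Each non-leaf cluster is the union of its two children, which share exactly one vertex.

The following observation holds because a path meets a subtree in a subpath.

$(\ast)$ If neither end of a path is a non-boundary vertex of a cluster $Z$, then the path's edges in $Z$, if any, form the spine of $Z$.

In particular, the spine of a non-leaf cluster is a union of spines of its children.

Assign customer $i$ to the deepest cluster $C(i)$ containing $P_i$. This is not a leaf. Its two children split $P_i$ into nonempty halves $P_{i1}$ and $P_{i2}$.

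Let $D=\lceil\log m/\log\log m\rceil$. Each non-leaf cluster $C_0$ whose depth is divisible by $D$ defines a *piece*. The *inner clusters* of the piece are the non-leaf descendants of $C_0$, including itself, at relative depth less than $D$. Its *bottom clusters* are the children of inner clusters that are not themselves inner. The bottom clusters partition the edges of $C_0$. The piece's customers are those assigned to its inner clusters. Every customer belongs to exactly one piece.

**Lemma 5.** Suppose the customers of a piece have total budget $B'>0$ and pay $r'$ under $p^*$. In polynomial time, one can price $C_0$ so that they pay at least $r'^2/(144B')$.

**Proof of Theorem 2 from the lemma.** Group the pieces by the depth of $C_0$, as in [12]. There are $t=O(\log\log m)$ groups. Pieces in one group are edge-disjoint, so their pricings can be combined. By Cauchy–Schwarz, the best group earns at least
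$$\frac1t\sum_{\text{pieces}}\frac{r'^2}{144B'}\ge\frac{\mathrm{OPT}^2}{576\,tB}.$$
The larger of this and (5) is at least their geometric mean, which is $\mathrm{OPT}/(48\sqrt{t(\log M+1)})$. ∎

### 4.3 Configurations

We now prove Lemma 5. Fix a piece and let $\rho=1+1/D$. Write $a\approx b$ if $a\le\rho b$ and $b\le\rho a$. Let $\Lambda$ consist of 0 and the powers of $\rho$ in $[1,L]$. Each child $Z$ of an inner cluster will receive a *label* $\lambda(Z)\in\Lambda$, which estimates the price of its spine.

We build an auxiliary rooted tree. Each node has a finite set of states, and each parent–child pair has a compatibility relation.

**Cluster nodes.** Each inner cluster $C$ is a node, and these nodes are arranged as in the hierarchy. A state of $C$ lists the labels of both children of every cluster on the way from $C_0$ to $C$, inclusive. It must extend the state of the parent. If $C\ne C_0$, we also require
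$$\lambda(C)\approx\sum_Z\lambda(Z),$$
where the sum is over the children whose spines make up the spine of $C$.

**Vertex nodes.** Let $Z$ be a bottom cluster with boundary vertices $o,o'$. Take $o'=o$ if there is only one. Attach a copy of the tree $Z$, rooted at $o$, as a child of the node for the parent cluster of $Z$.

A state of the node $(Z,v)$ consists of a copy of that parent cluster's state and a pair $(\alpha,\alpha')\in\{0,\dots,L\}^2$. We impose these rules:

- The copied state is passed down unchanged.
- At $o$, we have $\alpha=0$. At $o'$, we have $\alpha'=0$ and $\alpha\approx\lambda(Z)$.
- Moving down an edge $e$ increases $\alpha$ by some $p(e)\ge0$. It decreases $\alpha'$ by $p(e)$ if $e$ is on the spine, and increases $\alpha'$ by $p(e)$ otherwise.

Each node has at most $|\Lambda|^{2D}(L+1)^2=m^{O(1)}$ states, since $|\Lambda|=O(\log^2m)$.

A *configuration* is a compatible choice of states at all nodes. It defines a pricing $p$ of $C_0$. The numbers $\alpha,\alpha'$ at $(Z,v)$ are exactly the prices of the paths from $v$ to $o$ and $o'$. By induction from the bottom clusters, each label is within a factor $\rho^D<3$ of its spine's price.

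**Estimating a half-path.** Consider $P_{ik}$. Let $v$ be the endpoint of $P_i$ in this half, and let $Z$ be the bottom cluster containing the half's edge at $v$. The child of $C(i)$ that contains $P_{ik}$ is partitioned into $Z$ and the siblings of the clusters met while descending from that child to $Z$. By $(\ast)$, $P_{ik}$ consists of the spines of some of these siblings, together with a path in $Z$ from a boundary vertex to $v$.

Let $X_{ik}$ be the sum of the labels of those spines and the appropriate one of $\alpha,\alpha'$. This is a function of the state of the single node $\nu_{ik}=(Z,v)$. It is within a factor 3 of $p(P_{ik})$. Two further properties will be used:

- The state of $\nu_{ik}$ determines the state of $C(i)$.
- The nodes $\nu_{i1}$ and $\nu_{i2}$ lie in different child subtrees of the node $C(i)$.

Define the *score* of a configuration to be
$$\sum_i(X_{i1}+X_{i2})\,\mathbf 1[X_{i1}\le b_i]\,\mathbf 1[X_{i2}\le b_i],$$
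summed over the customers of the piece. Under the prices $p/6$, every customer counted in the score buys and pays at least $(X_{i1}+X_{i2})/18$. So $p/6$ earns at least $1/18$ of the score.

The pricing $p^*$ gives a configuration by rounding each spine price down to $\Lambda$. In it, $p^*(P_{ik})/2\le X_{ik}\le p^*(P_{ik})$. Its score is therefore at least $r'/2$.

### 4.4 The LP and its rounding

For each node $\nu$, the LP has a probability distribution $x_\nu$ on its states. For each parent–child pair $\nu,\nu'$, it has a distribution $x_{\nu\nu'}$ on compatible pairs of states, with marginals $x_\nu$ and $x_{\nu'}$.

For a customer $i$, an index $k\in\{1,2\}$ and a state $\sigma$ of $C(i)$, define the linear expressions
$$a_{ik\sigma}=\sum_{\sigma'}x_{\nu_{ik}}(\sigma')\frac{X_{ik}(\sigma')}{b_i},\qquad c_{ik\sigma}=\sum_{\sigma'}x_{\nu_{ik}}(\sigma').$$
Both sums range over the states $\sigma'$ that extend $\sigma$ and have $X_{ik}(\sigma')\le b_i$. The LP is
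$$\max\sum_{i,k,\sigma}b_i\,y_{ik\sigma}\qquad\text{subject to}\qquad0\le y_{ik\sigma}\le\min\{a_{ik\sigma},\,c_{i,3-k,\sigma}\}.$$
It has polynomial size. Every configuration gives a feasible solution whose objective equals its score. So the optimum $V$ is at least $r'/2$.

Sample the root's state from its distribution. Given state $\sigma$ at $\nu$, sample each child $\nu'$ independently from $x_{\nu\nu'}(\sigma,\cdot)/x_\nu(\sigma)$. This produces a configuration in which every node $\nu$ has marginal $x_\nu$.

Conditional on the state of $C(i)$, the variables $X_{i1}$ and $X_{i2}$ are independent. States of probability zero have $y_{ik\sigma}=0$, and we omit them. Then
$$\mathbb E[\text{score}]=\sum_{i,k,\sigma}b_i\frac{a_{ik\sigma}\,c_{i,3-k,\sigma}}{x_{C(i)}(\sigma)}\ \ge\ \sum_{i,k,\sigma}\frac{b_i\,y_{ik\sigma}^2}{x_{C(i)}(\sigma)}\ \ge\ \frac{V^2}{2B'}\ \ge\ \frac{r'^2}{8B'}.$$
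The second inequality is Cauchy–Schwarz, using $\sum_{i,k,\sigma}b_ix_{C(i)}(\sigma)=2B'$.

To derandomize, fix the states from the top down by conditional expectations. Each term of the score depends on two nodes of a Markov process on a tree with polynomially many states. Its conditional expectation can therefore be computed by dynamic programming. The resulting pricing $p/6$ earns at least $r'^2/(144B')$. This proves Lemma 5. ∎

## 5. Proof of Theorem 3

In Theorem 4, $\log m$ grows like $hR$. To obtain a gap close to $\sqrt{\log m}$, we need a gadget with only $R=h$ options.

### 5.1 Published results used

**(F1) Unique games with constant completeness** [18]. For every $\gamma>0$ there is a $k_0$ for which the following is NP-hard. Given a projection game whose maps are affine bijections of $\mathbb F_2^{k_0}$, distinguish value at least $1/4$ from value at most $\gamma$.

This is the standard corollary of the 2-to-2 Games Theorem, whose constraints are $\mathbb F_2$-linear. Split each 2-to-2 constraint into two bijections and take the bipartite double cover.

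**(F2) Parallel repetition** [9]. If a projection game has value at most $\gamma$, its $t$-fold product has value at most $(4\gamma)^{t/4}$.

**(F3) Reed–Muller testing** [6, Theorem 1]. For $0\le d<k$, let $\mathcal D$ be the code of polynomials $\mathbb F_2^k\to\mathbb F_2$ of degree at most $k-d-1$. There is an absolute constant $c_0>0$ such that, for every $\beta:\mathbb F_2^k\to\mathbb F_2$ and a uniform affine subspace $H$ of codimension $d$,
$$\Pr_H\Big[\sum_{a\in H}\beta(a)=1\Big]\ge c_0\min\{1,\,2^{-d}\operatorname{dist}(\beta,\mathcal D)\}.$$
Here $\operatorname{dist}$ is unnormalized Hamming distance. Recall that $\mathcal D$ is the dual of the code of polynomials of degree at most $d$, and has minimum weight $2^{d+1}$.

**(F4) Hypercontractivity** [19, Chapters 9–10]. Fix $r\ge2$, an integer $s$, and a two-point distribution. Every multilinear polynomial $Q$ of degree at most $s$ in independent variables with this distribution satisfies $\|Q\|_r\le C\|Q\|_2$. The constant $C$ does not depend on the number of variables.

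### 5.2 Parameters and noise

Fix an even integer $r\ge4$. Let $D=\lceil2r/c_0\rceil$ and $s=2D$, and choose $d$ with $2^d>rs$. In this section, constants denoted $C$, $C'$ or $O(\cdot)$ may depend on $r$. Let $\ell$ be a sufficiently large multiple of $r$, and put
$$R=2^\ell,\qquad K=R^{4/r},\qquad\tau=R^{-(rs+4r+2)}.$$

Take the game from (F1) with a small enough constant $\gamma$, and repeat it $\ell/r$ times. Its maps are affine bijections of $\mathbb F_2^k$, where $k=\Theta(\ell)$. In the yes case, $\operatorname{val}\ge R^{-2/r}$. In the no case, (F2) gives $\operatorname{val}\le\tau/R^2\le\tau/(sR)$.

Let $\mathcal C$ be the additive group of maps $\mathbb F_2^k\to\mathbb F_2^\ell$ whose coordinates have degree at most $d$. It contains the constant maps and is invariant under affine bijections of the domain. Also $\log|\mathcal C|=\ell^{O(1)}$. Its characters are
$$\chi_\alpha(x)=(-1)^{\sum_a\langle\alpha(a),x(a)\rangle},\qquad\alpha:\mathbb F_2^k\to\mathbb F_2^\ell.$$
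The character $\chi_\alpha$ is trivial exactly when every coordinate of $\alpha$ lies in $\mathcal D$.

Call $\alpha$ *sparse* if its support has at most $s$ points. Call a character sparse if it has a sparse representative. Since $rs<2^d$, this representative is unique. For the same reason, a product of $r$ sparse characters is trivial only if their sparse representatives sum to zero.

For $g:\mathcal C\to\mathbb R$, define
$$\operatorname{Inf}_a(g)=\sum_{\alpha\text{ sparse},\ \alpha(a)\ne0}\hat g(\alpha)^2.$$
This is convex in $g$, and $\sum_a\operatorname{Inf}_a(g)\le s\|g\|_2^2$.

Let the *noise* $\zeta\in\mathcal C$ be a sum of $t=2^d\ell/r$ independent terms $z\mathbf 1_H$. In each term, $z\in\mathbb F_2^\ell$ is uniform and $H$ is an independent uniform affine subspace of codimension $d$. For every $a$,
$$\Pr[\zeta(a)=0]\ge(1-2^{-d})^t\ge R^{-2/r}.\tag{6}$$
Define $Tg(x)=\mathbb E\,g(x+\zeta)$. Then $T\chi_\alpha=\lambda_\alpha^t\chi_\alpha$, where
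$$\lambda_\alpha=\Pr_H\Big[\sum_{a\in H}\alpha(a)=0\Big]\in[0,1].$$

### 5.3 Three analytic lemmas

**Lemma 6.** Every non-sparse character has $T$-eigenvalue at most $R^{-2}$.

*Proof.* Suppose $1-\lambda_\alpha<c_0D2^{-d}$. By (F3), for each $z\in\mathbb F_2^\ell$ the function $\langle z,\alpha\rangle$ is congruent modulo $\mathcal D$ to some $\beta_z$ of weight less than $D$.

The word $\beta_z+\beta_{z'}+\beta_{z+z'}$ lies in $\mathcal D$ and has weight less than $3D<2^{d+1}$, so it is zero. Hence $\beta_z=\langle z,\beta\rangle$ for some $\beta:\mathbb F_2^k\to\mathbb F_2^\ell$, and $\chi_\beta=\chi_\alpha$. The average weight of $\beta_z$ is $|\operatorname{supp}\beta|/2$, so $\beta$ is sparse.

A non-sparse character therefore has $\lambda_\alpha^t\le\exp(-c_0D\ell/r)\le R^{-2}$. ∎

**Lemma 7.** Let $P=\sum_{\alpha\text{ sparse}}c_\alpha\chi_\alpha$ have $\|P\|_2\le1$ and all influences at most $\tau$. Then $\|P\|_r\le C\|P\|_2+R^{-2}$.

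*Proof.* We have
$$\mathbb EP^r\le\sum_{\alpha_1+\dots+\alpha_r=0}\ \prod_i|c_{\alpha_i}|.$$
In every tuple in this sum, each point lies in none of the supports or in at least two. We split the tuples into two classes.

*Each point lies in zero or two supports.* The two nonzero values at any such point are equal. With independent uniform signs $\epsilon_{a,z}$, put
$$Q=\sum_\alpha|c_\alpha|\prod_{a\in\operatorname{supp}\alpha}\epsilon_{a,\alpha(a)}.$$
These tuples contribute at most $\mathbb EQ^r$. Since $\|Q\|_2=\|P\|_2$, (F4) bounds this by $(C\|P\|_2)^r$.

*Some point lies in at least three supports.* Let the independent variables $\xi_a$ equal $2$ with probability $1/3$ and $-1$ otherwise. Then $\mathbb E\xi_a=0$, $\mathbb E\xi_a^2=2$, and $\mathbb E\xi_a^j\ge1$ for all $j\ge2$. Put
$$Y=\sum_\alpha|c_\alpha|\prod_{a\in\operatorname{supp}\alpha}\xi_a,$$
and let $Y_a$ consist of the terms that contain $\xi_a$. At most $R^s$ sparse maps have any given support, so Cauchy–Schwarz gives
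$$\|Y\|_2^2\le(2R)^s,\qquad\|Y_a\|_2^2\le(2R)^s\operatorname{Inf}_a(P).$$
All monomials in the $\xi_a$ have nonnegative expectation. By Hölder's inequality and (F4), the tuples in this class contribute at most
$$\binom r3\sum_a\mathbb E[Y_a^3Y^{r-3}]\le CR^{rs/2}\sum_a\operatorname{Inf}_a(P)^{3/2}\le CsR^{rs/2}\sqrt\tau\le R^{-2r}.$$
Add the two bounds and take $r$-th roots. ∎

**Lemma 8.** If $g:\mathcal C\to[0,1]$ has all influences at most $\tau$, then
$$\Pr_x\Big[\max_{j\in\mathbb F_2^\ell}Tg(x+j)>K\,(\mathbb Eg+1/R)\Big]\le2/R.$$

*Proof.* Let $g_0$ be the projection of $g$ onto the sparse characters. Put $\kappa=\mathbb Eg+1/R$. By Hölder's inequality and Lemma 7,
$$\|g_0\|_2^2=\langle g,g_0\rangle\le(\mathbb Eg)^{1-1/r}\big(C\|g_0\|_2+R^{-2}\big).$$
It follows that $\|g_0\|_2\le C(\mathbb Eg)^{1-1/r}+1/R=O(R^{1/r}\kappa)$.

The operator $T$ only shrinks Fourier coefficients, so Lemma 7 also applies to $Tg_0$. It gives $\|Tg_0\|_r\le C'R^{1/r}\kappa$. By Markov's inequality,
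$$\Pr\big[|Tg_0|>C'R^{3/r}\kappa\big]\le R^{-2}.$$
By Lemma 6, $\|T(g-g_0)\|_2\le R^{-2}$, so
$$\Pr\big[|T(g-g_0)|>1/R\big]\le R^{-2}.$$
For large $R$, these bounds give $\Pr[Tg>K\kappa]\le2R^{-2}$. Take a union bound over the $R$ shifts. ∎

### 5.4 The gadget

- A random member of $U$ is $(v,x)$, where $v$ is a random left vertex and $x\in\mathcal C$ is uniform.
- A random member of $W$ is $(q,y)$, where $q$ is a random right vertex and $y\in\mathcal C$ is uniform.
- Option $j\in\mathbb F_2^\ell$ of $(v,x)$ draws $e\sim v$ and noise $\zeta$, and outputs $\big(q_e,\,(x+j+\zeta)\circ\pi_e^{-1}\big)$.
- The reference distribution outputs $(q_e,y)$, with $e\sim v$ and $y$ uniform.

There are $R$ options, and (1) holds because $x$ is uniform. The joint probabilities arise from uniform choices of an edge, at most two members of $\mathcal C$, and $t$ noise terms. So $\log S=O(\ell\log N)+\ell^{O(1)}$, where $N$ is the size of the instance from (F1).

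**Completeness.** Take labels $a_v,b_q$ that satisfy at least an $R^{-2/r}$ fraction of the edges. The set $A=\{(q,y):y(b_q)=0\}$ has measure $1/R$. Let $(v,x)$ use option $j=x(a_v)$. Its output lies in $A$ whenever $e$ is satisfied and $\zeta(a_v)=0$. By (6), the gadget is $(R^{-4/r},R)$-complete.

**Soundness.** Given $f:W\to[0,1]$, write $f_q=f(q,\cdot)$ and
$$g_v(x)=\mathbb E_{e\sim v}f_{q_e}(x\circ\pi_e^{-1}).$$
The expectation of $f$ under option $j$ of $(v,x)$ is $Tg_v(x+j)$. Its reference expectation is $\mathbb Eg_v$.

We have $\chi_\alpha(x\circ\pi^{-1})=\chi_{\alpha\circ\pi}(x)$. Together with convexity, this gives
$$\operatorname{Inf}_a(g_v)\le\mathbb E_{e\sim v}\operatorname{Inf}_{\pi_e(a)}(f_{q_e}).$$
In the no case, (4) yields $\mathbb E_v\max_a\operatorname{Inf}_a(g_v)\le s\cdot\operatorname{val}\le\tau/R$. So Lemma 8 applies to $g_v$ except with probability at most $1/R$ over $v$.

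Consequently $\max_jTg_v(x+j)-K\,\mathbb Eg_v$ is at most $K/R$, except with probability at most $3/R$. It is always at most 1. The gadget is therefore $(K,4K/R)$-sound.

### 5.5 Conclusion of the proof

Apply Theorem 4 with $h=R$. In the yes case, $\mathrm{OPT}\ge R^{1-4/r}/2$. In the no case, $\mathrm{OPT}=O(R^{4/r}\log R)$. The gap is at least $R^{1-9/r}$ for large $R$.

Choose $\ell$ so that $R=\Theta(\log^2N)$. Then $\log S=O(R)$ and $\log m=O(R^2)$, and the reduction takes time $2^{O(\log^4N)}$. If $r\ge9/\varepsilon$, then
$$(\log m)^{1/2-\varepsilon}=O(R^{1-2\varepsilon})<R^{1-9/r}$$
for large $N$. A polynomial-time algorithm with this ratio would therefore place NP in QP. ∎

## References

1. S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup. Maintaining information in fully dynamic trees with top trees. *ACM Trans. Algorithms*, 2005.
2. S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM*, 1998.
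3. S. Arora, S. Safra. Probabilistic checking of proofs: a new characterization of NP. *J. ACM*, 1998.
4. M.-F. Balcan, A. Blum. Approximation algorithms and online mechanisms for item pricing. *EC*, 2006.
5. B. Barak, P. Gopalan, J. Håstad, R. Meka, P. Raghavendra, D. Steurer. Making the long code shorter. *SIAM J. Comput.*, 2015.
6. A. Bhattacharyya, S. Kopparty, G. Schoenebeck, M. Sudan, D. Zuckerman. Optimal testing of Reed–Muller codes. *FOCS*, 2010. arXiv:0910.0641.
7. P. Chalermsook, J. Chuzhoy, S. Kannan, S. Khanna. Improved hardness results for profit maximization pricing problems with unlimited supply. *APPROX*, 2012.
8. E. Demaine, U. Feige, M. Hajiaghayi, M. Salavatipour. Combination can be hard: approximability of the unique coverage problem. *SIAM J. Comput.*, 2008.
9. I. Dinur, D. Steurer. Analytical approach to parallel repetition. *STOC*, 2014. arXiv:1305.1979.
10. K. Elbassioni, R. Raman, S. Ray, R. Sitters. On profit-maximizing pricing for the highway and tollbooth problems. *SAGT*, 2009. arXiv:0901.1140.
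11. U. Feige. A threshold of ln n for approximating set cover. *J. ACM*, 1998.
12. I. Gamzu, D. Segev. A sublogarithmic approximation for tollbooth pricing on trees. *Math. Oper. Res.*, 2017. Preliminary version arXiv:1002.2084.
13. F. Grandoni, T. Rothvoß. Pricing on paths: a PTAS for the highway problem. *SIAM J. Comput.*, 2016. arXiv:1004.3051.
14. A. Gupta, K. Talwar, D. Witmer. Sparsest cut on bounded treewidth graphs: algorithms and hardness results. *STOC*, 2013. arXiv:1305.1347.
15. V. Guruswami, J. Hartline, A. Karlin, D. Kempe, C. Kenyon, F. McSherry. On profit-maximizing envy-free pricing. *SODA*, 2005.
16. M. Hoefer, L. Kauther, P. Pabst, B. Peis, K. V. Tran. Fare zone assignment on trees. arXiv:2512.19493.
17. S. Khot, G. Kindler, E. Mossel, R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.*, 2007.
18. S. Khot, D. Minzer, M. Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. *Ann. of Math.*, 2023. This completes the proof of the 2-to-2 Games Theorem, developed jointly with I. Dinur and G. Kindler.
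19. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
20. R. Raz. A parallel repetition theorem. *SIAM J. Comput.*, 1998.
21. A. Turko, J. Byrka. Sublogarithmic approximation for tollbooth pricing on a cactus. arXiv:2305.05405.
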